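\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Av}{Av}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\e}{\varepsilon}
\newcommand{\se}{\mathsf e}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the Thouless relation for finite-volume random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
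We study $N\times N$ Gaussian block band matrices (the Wegner orbital model) on a torus of dimension 1 or 2, threaded by a magnetic flux. Edwards and Thouless proposed that the curvature of an energy level with respect to the flux, in units of the level spacing $\Delta$, measures the conductance $g$. We prove this relation with its exact constant, assuming that $g$ and the number of blocks are at least $N^\delta$ for some $\delta>0$. In the bulk, the curvatures divided by $g\Delta/\pi$ follow the Zakrzewski--Delande law $2\pi^{-1}(1+\kappa^2)^{-2}\dd\kappa$, and the level velocities are Gaussian with variance $g\Delta^2/(2\pi^2)$. We also show that near a bulk energy the current operator, written in the eigenbasis, converges to a GUE matrix independent of the eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Anderson transition \cite{And} separates conducting disordered samples from insulating ones. One way to tell them apart is to twist the periodic boundary condition by a phase $e^{\ii\phi}$ and to follow the eigenvalues $\lambda_i(\phi)$. A localized state hardly feels the twist, while an extended state does. Edwards and Thouless \cite{ET} argued that in a metal
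\begin{equation}\label{thouless}
|\lambda_i''(0)|/\Delta\asymp g ,
\end{equation}
where $\Delta$ is the mean level spacing and $g$ is the conductance in units of $e^2/h$. This \emph{Thouless relation} underlies the scaling theory of localization \cite{AALR}. Its derivation makes two assumptions: the matrix elements of the current are uncorrelated with the levels, and their size is given by the Kubo formula down to frequencies of order $\Delta$.

The prediction was later made more precise. The variance of the velocities $\lambda_i'(0)$ was related to $g$ in \cite{AM,SA}. Zakrzewski and Delande \cite{ZD} conjectured a universal law for the curvatures. Von Oppen \cite{vO} and Fyodorov and Sommers \cite{FS} derived it for Gaussian ensembles under an independent perturbation. Numerical tests for band matrices and for the Anderson model are in \cite{CGIMZ,BHMM}.

On the rigorous side, the metallic phase of random band matrices is now well understood at a fixed boundary condition. Delocalization, quantum diffusion and bulk universality were proved in \cite{YY} for $d=1$, in \cite{DYYY2} for $d=2$, and in \cite{DYYY3} for $d\ge3$. The method was extended to block Schr\"odinger operators in \cite{TYY} and to general entries in \cite{ER}. Recent progress includes exponential lower bounds on the localization length in $d=2$ \cite{LY}, and results on the localized and critical regimes in $d=1$ \cite{Dro,FZ,GR}. For Wigner matrices, the overlaps $u_i^*Au_i$ with a \emph{deterministic} matrix $A$ are known to be Gaussian \cite{CES1,BL}. The current operator, however, is a function of the Hamiltonian. For Jacobi matrices, a Thouless conductance defined through band widths was compared with the Landauer conductance in \cite{BJLP}. To our knowledge, \eqref{thouless} has not been proved for any diffusive model.

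In this paper we prove \eqref{thouless}, together with both assumptions behind it, for Gaussian band matrices in dimensions 1 and 2.

\subsection{The model}

\begin{definition}[Band matrix]
Fix $d\in\{1,2\}$ and let $\T=(\mathbb Z/n\mathbb Z)^d$. Each $a\in\T$ labels a block of $\nu=W^d$ sites, and $N=\nu n^d$. Set
\[
S_{ab}=\frac{\mathbf 1(|a-b|_1\le1)}{2d+1},\qquad s_{xy}=\frac{S_{ab}}{\nu}\quad\text{for } x\in a,\ y\in b .
\]
Let $H$ be the complex Hermitian matrix whose entries are independent centered Gaussians up to symmetry, with $\E|H_{xy}|^2=s_{xy}$, and with $\E H_{xy}^2=0$ for $x\neq y$.
\end{definition}

\begin{definition}[Flux and current]
For sites $x\in a$, $y\in b$ with $|a-b|_1\le1$, let $\se_{xy}\in\{-1,0,1\}$ be the first coordinate $(b-a)_1$. Put $\se_{xy}=0$ otherwise. Define
\[
H(\phi)_{xy}=e^{\ii\phi\se_{xy}/n}H_{xy},\qquad J_{xy}=\ii\se_{xy}H_{xy},\qquad Q_{xy}=\se_{xy}^2H_{xy}.
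\]
Then $H'(0)=J/n$ and $H''(0)=-Q/n^2$. We call $J$ the \emph{current operator}.
\end{definition}

The matrix $H(\phi)$ is gauge equivalent to $H$ with its boundary condition twisted by $e^{\ii\phi}$. Throughout the paper we assume that, for a constant $\delta>0$,
\begin{equation}\label{metal}
n\ge N^\delta,\qquad g_0:=N/n^2\ge N^\delta .
\end{equation}
The condition on $g_0$ reads $W^2\ge N^{1+\delta}$ for $d=1$, and $W^2\ge N^\delta$ for $d=2$. For $d=1$, localization sets in at $W^2\asymp N$.

Let $m(z)$ be the Stieltjes transform of the semicircle law. For $E\in(-2,2)$, put
\begin{equation}\label{drude}
\rho=\tfrac12\sqrt{4-E^2},\qquad \sigma^2=\frac{2}{2d+1},\qquad \Delta=\frac{\pi}{N\rho},\qquad g=\frac{2\pi\rho\sigma^2}{n^2\Delta}=2\rho^2\sigma^2g_0 .
\end{equation}
The diffusion constant of the model is $\rho\sigma^2$, so $g$ is the Drude conductance given by the Einstein relation.

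\subsection{Overview of the main results}
We establish the following.
\begin{itemize}
\item \textbf{Thouless relation} (Theorem \ref{thm:main} and Corollary \ref{cor:sample}). Level velocities and curvatures have explicit limit laws, whose scales are fixed by $g$. The curvature law can be read from a single sample.
\item \textbf{Gaussian current matrix} (Theorem \ref{thm:GUE}). The matrix elements of $J$ between nearby eigenvectors are asymptotically Gaussian and independent of the eigenvalues.
\end{itemize}
Both rest on the following estimate.
\begin{itemize}
\item \textbf{Kubo formula} (Theorem \ref{thm:kubo}). The current-current correlation keeps its Drude value far below the Thouless energy $n^{-2}$, down to $N^{-1+\e}$.
\end{itemize}
We do not treat $d\ge3$ or real symmetric matrices. Our limit theorems are in distribution, and we do not prove convergence of the moments of the curvature.

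\subsection{New ideas}
The method of \cite{YY,TYY} follows traces of alternating products of resolvents and block projections, the $G$-loops, along a stochastic characteristic flow (see also \cite{SW}). Ward's identity and parity symmetry control the resulting \emph{loop hierarchy}. We enlarge this hierarchy by loops in which the current takes the place of a block projection.

Above the Thouless energy the resolvent does not see the topology of the torus. There $J$ is a commutator, so the new loops reduce to ordinary two-loops, and parity removes the loop with one current. Below the Thouless energy this reduction fails. We show instead that the loop with two currents is almost conserved by the flow, and that each current gains a factor $\sqrt\eta$ in operator norm. This gain is analogous to the rule found for deterministic traceless observables of Wigner matrices in \cite{CES2}, which was proved along the flow in \cite{CEH}. Schatten norms are also used along the flow in \cite{LY}.

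The flow stops short of the level spacing. To reach single eigenvectors we integrate by parts along vector fields that rotate nearby eigenvectors into each other. A band matrix is not invariant under these rotations, but quantum unique ergodicity makes the defect small. This gives a Stein identity for $J$, in the spirit of \cite{CM}, and replaces the eigenvector moment flow of \cite{BY}. The same identity shows that the contribution of distant levels to the curvature cancels the term coming from $H''(0)$.

\medskip\noindent\textbf{Organization of the remaining text.}
Section \ref{sec:main} states the results, and Section \ref{sec:tools} collects the tools. Section \ref{sec:proof} derives the main results from Theorem \ref{thm:kubo} and four further statements. Two of them are proved in Section \ref{sec:rot}, and the other two in Appendix \ref{app}. Section \ref{sec:hier} proves Theorem \ref{thm:kubo} and uses only Section \ref{sec:tools}.

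We write $P_a$ for the projection onto block $a$, and $\av A_a=\nu^{-1}\tr P_aA$. A vector $f$ on $\T$ is identified with the matrix $\sum_af_aP_a$, and $\Av_a$ is the average over $a\in\T$. We put $G(z)=(H-z)^{-1}$ and $\Pi(\eta)=\mathbf 1(|H-E|\le\eta)$. The notation $\xi\prec\zeta$ means that $\mathbb P(|\xi|>N^\tau\zeta)\le N^{-D}$ for all fixed $\tau,D>0$ and large $N$. All our random variables have polynomially bounded moments, so such bounds pass to expectations. Estimates are uniform for $E$ in compact subsets of $(-2,2)$.

\section{Main results}\label{sec:main}

Let $\lambda_i$ and $u_i$ be the eigenvalues and eigenvectors of $H$. The spectrum is almost surely simple, so $\lambda_i(\phi)$ is smooth near $\phi=0$. Fix $E\in(-2,2)$ and define
\[
\omega_i=\frac{\lambda_i-E}{\Delta},\qquad v_i=\frac{\sqrt2\,\pi\lambda_i'(0)}{\sqrt g\,\Delta},\qquad \kappa_i=\frac{\pi\lambda_i''(0)}{g\Delta}.
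\]
Let $(\omega_i^\infty)$ be the sine process of unit density. Let $V$ be an independent infinite GUE matrix with $\E|V_{ij}|^2=1$, and put
\begin{equation}\label{kinf}
\kappa_i^\infty=\frac1\pi\lim_{L\to\infty}\sum_{0<|\omega^\infty_j-\omega^\infty_i|\le L}\frac{|V_{ij}|^2}{\omega_i^\infty-\omega_j^\infty}.
\end{equation}

\begin{theorem}[Thouless relation]\label{thm:main}
Assume \eqref{metal}. The marked point process $\{(\omega_i,v_i,\kappa_i)\}$ converges in law to $\{(\omega_i^\infty,V_{ii},\kappa_i^\infty)\}$. For every bounded continuous $\psi:\R^3\to\R$ that vanishes for large $|\omega|$,
\begin{equation}\label{intensity}
\lim_{N\to\infty}\E\sum_i\psi(\omega_i,v_i,\kappa_i)=\int\psi(\omega,v,\kappa)\,\dd\omega\,\frac{e^{-v^2/2}\dd v}{\sqrt{2\pi}}\,\frac{2\,\dd\kappa}{\pi(1+\kappa^2)^2}.
\end{equation}
\end{theorem}

\begin{corollary}[A single sample]\label{cor:sample}
Let $I\subset(-2,2)$ be a compact interval of positive length. The empirical distribution of the numbers $\pi\lambda_i''(0)/(g(\lambda_i)\Delta(\lambda_i))$ with $\lambda_i\in I$ converges weakly in probability to $2\pi^{-1}(1+\kappa^2)^{-2}\dd\kappa$. In particular, the median of $|\lambda_i''(0)|/(g\Delta)$ converges to $\kappa_*/\pi$, where $\arctan\kappa_*+\kappa_*/(1+\kappa_*^2)=\pi/4$.
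\end{corollary}

The next two theorems justify the two assumptions of \cite{ET}.

\begin{theorem}[Gaussian current matrix]\label{thm:GUE}
Assume \eqref{metal}. Label the points so that $\omega_0<0\le\omega_1$, and give the eigenvectors independent uniform phases. For each fixed $q$, the family $(\omega_i,\sqrt N u_i^*Ju_j/\sigma)_{|i|,|j|\le q}$ converges in law to $(\omega_i^\infty,V_{ij})_{|i|,|j|\le q}$.
\end{theorem}

\begin{theorem}[Kubo formula]\label{thm:kubo}
Assume \eqref{metal}. Uniformly in $\eta\ge N^{-1}$,
\begin{equation}\label{opJ}
\|\Pi(\eta)J\Pi(\eta)\|\prec\sqrt\eta .
\end{equation}
Fix $\e>0$, and let $z_j=E\pm\ii K_j/N$, with arbitrary signs and $N^\e\le K_1\le K_2\le N^{\delta/3}$. Then
\begin{equation}\label{kubo}
\frac1N\tr G(z_1)JG(z_2)J=\sigma^2m(z_1)m(z_2)+O_\prec(K_1^{-1}),\qquad \tr\big(J\im G(z_1)\big)\prec\sqrt{N/K_1}.
\end{equation}
\end{theorem}

\section{Main tools}\label{sec:tools}

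\subsection{$G$-loops and propagators}
Put $E_a=P_a/\nu$, $\ell(\eta)=\min(\eta^{-1/2},n)$ and $B(\eta)=(\nu\ell(\eta)^d\eta)^{-1}$. For $\eta\le1$, the function $B$ is non-increasing and
\[
\max\{\nu^{-1},(N\eta)^{-1}\}\le B(\eta)\le(N\eta)^{-1}+g_0^{-1}.
\]
The following theorem is our only input on band matrices. It is contained in \cite[Section 2]{YY} for $d=1$ and in \cite[Section 2]{DYYY2} for $d=2$. Parts (b) and (d) are stated there along the flow, in the form of \cite[Theorems 5.1 and 5.2]{TYY}, and transfer to $H$ by scaling.

\begin{theorem}\label{thm:input}
Assume \eqref{metal} and fix $\tau,D>0$. Let $z=E+\ii\eta$ with $N^{-1+\tau}\le\eta\le1$, and write $G=G(z)$, $m=m(z)$.
\begin{itemize}
\item[(a)] $\av G_a-m\prec B$, and $N\|u_i\|_\infty^2\prec1$ for bulk eigenvectors.
\item[(b)] $\tr\prod_{i=1}^k(G_iE_{a_i})\prec B^{k-1}$ for fixed $k$ and any $G_i\in\{G,G^*\}$.
\item[(c)] Let $(G',m')$ be $(G,m)$ or $(G^*,\bar m)$, and let $\Theta=mm'(1-mm'S)^{-1}$. Then $\tr(GE_aG'E_b)-\nu^{-1}\Theta_{ab}$ is $O_\prec(B^2)$, and its expectation is $O_\prec(B^3)$.
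\item[(d)] $\|P_aGP_b\|\prec N^{-D}$ if $|a-b|\ge N^\tau\ell(\eta)$.
\item[(e)] For fixed $E$, all correlation functions of $(\omega_i)$ converge vaguely to those of the sine process.
\end{itemize}
\end{theorem}

We also use $\|J\|+\|Q\|\lesssim\|H\|\prec1$. To state some consequences, put $K_*=g_0^{1/3}$ and define
\[
\xi^{ij}(a)=Nu_i^*E_au_j,\qquad \mathring\xi^{ij}=\xi^{ij}-\delta_{ij},\qquad \zeta^2=\Av_a\sum_{i,j}|\mathring\xi^{ij}(a)|^2 ,
\]
where the sum runs over eigenvalues within $K_*/N$ of $E$. Note that $\Av_a\xi^{ij}=\delta_{ij}$ and $|\xi^{ij}|^2\le\xi^{ii}\xi^{jj}$.

\begin{lemma}
For $z=E+\ii\eta$ with $N^{-1}\le\eta\le1$,
\begin{equation}\label{block}
\av{\Pi(\eta)}_a\prec\eta,\qquad\|P_a\Pi(\eta)\|^2\prec\nu\eta B,\qquad \av{|G|}_a\prec1,\qquad\|P_a|G|P_a\|\prec\nu B .
\end{equation}
For $\eta\ge N^{-1+\tau}$,
\begin{equation}\label{GQ}
N^{-1}\tr GQ=-\sigma^2m^2+O_\prec(B).
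\end{equation}
Finally, we have the quantum unique ergodicity bound
\begin{equation}\label{que}
\E\zeta^2\prec g_0^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
By (b), $\|P_aGP_a\|^{2p}\le\tr(P_aGP_aG^*)^p\prec\nu^{2p}B^{2p-1}$ for every $p$, so $\|P_aGP_a\|\prec\nu B$. Since $\Pi(\eta)\le2\eta\im G$, this and (a) give the first two bounds in \eqref{block}. They extend to $\eta\ge N^{-1}$ by monotonicity. The other two follow by splitting the spectrum into dyadic shells around $E$.

The variable $\tr GQ+\sum s_{xy}\se_{xy}^2G_{xx}G_{yy}$ is the Gaussian divergence of the vector field $\se_{xy}^2G_{yx}$. By Meyer's inequality \cite[Section 1.5]{Nua}, its $L^p$ norm is at most $C_p$ times that of
\[
\Big(\sum s_{xy}|G_{yx}|^2+\sum s_{xy}s_{x'y'}|G_{yx'}|^2|G_{y'x}|^2\Big)^{1/2}\prec(NB/\eta)^{1/2}\le NB .
\]
Here we used (b) and Ward's identity $GG^*=\im G/\eta$. Together with (a), this proves \eqref{GQ}.

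For \eqref{que} we argue as in \cite{YY}. Take $\eta=K_*/N$, so that $B=K_*^{-1}$, and let $F=E_a-N^{-1}$. Then $\sum|\mathring\xi^{ij}(a)|^2\le4K_*^2\tr(\im G\,F\im G\,F)$. The centering in $F$ removes the zero Fourier mode of $\Theta$. By (c), the trace therefore has expectation at most
\[
CN^{-1}\sum_{p\in(2\pi/n)\T,\ p\ne0}|p|^{-2}+O_\prec(K_*^{-3})\prec g_0^{-1}.\qedhere
\]
\end{proof}

\subsection{Flows}
Let $H_t$ be the matrix Brownian motion with $H_0=0$ and $H_1=H$ in law. Let $J_t$ be its current operator. For a non-real $z$, set
\[
z_t=z+(1-t)m(z),\qquad G_t=(H_t-z_t)^{-1},\qquad\gamma_t=\av{G_t}-m(z).
\]
Then $(H_t,J_t)/\sqrt t$ has the law of $(H,J)$, and $m(z_t/\sqrt t)=\sqrt t\,m(z)$. Thus the estimates above apply to $G_t$ for $t$ near 1. The covariations are
\[
\dd H A\,\dd H=S\av A\dd t,\qquad \dd H A\,\dd J=-\dd J A\,\dd H=S'\av A\dd t,\qquad\dd J A\,\dd J=S''\av A\dd t,
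\]
where $S'_{ab}=-\ii(b-a)_1S_{ab}$ and $S''_{ab}=(b-a)_1^2S_{ab}$. Note that $S'$ annihilates constants. It\^o's formula gives $\dd G=-G\,\dd H\,G+G(S\gamma)G\,\dd t$, and hence the following equation.

\begin{lemma}[Current loop hierarchy]
Let $G_1,G_2$ be the resolvent flows of two spectral parameters. Put $X=G_1JG_2$ and $\mathsf j=\av X$. Then
\begin{equation}\label{dX}
\begin{split}
\dd X={}&-G_1\dd H\,X-X\,\dd H\,G_2+G_1\dd J\,G_2\\
&+\big[G_1(S\gamma_1)X+X(S\gamma_2)G_2+G_1\big(S\mathsf j+S'(\gamma_2-\gamma_1)\big)G_2\big]\dd t .
\end{split}
\end{equation}
\end{lemma}

The quadratic variations of $\tr(A\,\dd H)$ and $\tr(A\,\dd J)$ grow at a rate at most
\begin{equation}\label{QV}
C\nu^{-1}\sum_{b,c}S_{bc}\|P_bAP_c\|_\HS^2 .
\end{equation}

\section{Proof of main results}\label{sec:proof}

In this section, in Section \ref{sec:rot} and in the appendix, we use microscopic units:
\[
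\wh H=N(H-E),\qquad \wh J=\sqrt NJ/\sigma,\qquad \wh G_K=(\wh H-\ii K)^{-1},\qquad\Pi_R=\mathbf 1(|\wh H|\le R).
\]
The eigenvalues of $\wh H$ are $\mu_i=\pi\omega_i/\rho$, and we put $w_i=(1+|\mu_i|)^{-1}$. Matrix indices $i,j,k,l,p,q$ refer to the eigenbasis. We fix a smooth $\theta:\R\to[0,1]$ that equals 1 on $[-1,1]$ and vanishes outside $[-2,2]$. Define the \emph{self-energy}
\[
\Sigma_K=\frac{Q}{2\sigma^2}+\wh J\wh G_K\wh J .
\]
By \eqref{opJ}, \eqref{block} and dyadic decomposition, for $K,R,R'\ge1$,
\begin{gather}
\tr\Pi_R\prec R,\qquad\sum_iw_i\xi^{ii}(a)\prec1,\qquad\|\Pi_R\wh J\Pi_R\|\prec\sqrt R,\label{mic1}\\
\|\wh G_K\wh J\Pi_K\|\prec K^{-1/2},\qquad\|\Pi_R\Sigma_K\Pi_{R'}\|\prec(1+R/K)^{1/2}(1+R'/K)^{1/2}.\label{mic2}
\end{gather}

\begin{lemma}[The self-energy is scalar]\label{lem:iso}
There is $c>0$ such that for $K=N^\e$ with fixed $\e\in(0,\delta/6]$, and for $1\le r\le K^c$, we have $\E\|\Pi_r(\Sigma_K-\ii\rho)\Pi_r\|_\HS^2\le K^{-c}$ when $N$ is large.
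\end{lemma}

\begin{definition}
An \emph{$r$-local word} in the \emph{letters} $A_1,\dots,A_s$ is a matrix
\[
\sum_{i_0,\dots,i_s}F(\mu_{i_0},\dots,\mu_{i_s})(A_1)_{i_0i_1}\cdots(A_s)_{i_{s-1}i_s}u_{i_0}u_{i_s}^* ,
\]
where the \emph{kernel} $F$ is smooth, is supported in $[-r,r]^{s+1}$, and satisfies $|F|+|\nabla F|=O(1)$. The length $s\ge0$ is fixed.
\end{definition}

A local word is a smooth function of $\wh H$ and of its letters. It commutes with their simultaneous unitary conjugation. From now on $V$ also denotes an $N\times N$ GUE matrix independent of $H$, with $\E|V_{xy}|^2=1$.

\begin{theorem}[Gaussian replacement]\label{thm:rep}
Let $\ft(A)$ be a finite vector of real-valued traces of $r$-local words in the letter $A$. Let $\Psi$ be a fixed smooth function, bounded together with its first two derivatives. There is $\e>0$, depending only on $\delta$ and the lengths of the words, such that for $1\le r\le N^\e$,
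\[
\E\Psi(\ft(\wh J))-\E\Psi(\ft(V))\to0 .
\]
\end{theorem}

\begin{lemma}[Local law on the microscopic scale]\label{lem:micro}
For fixed $L\ge1$, we have $\E|\tr\wh G_L-m(E+\ii0)|^2\le CL^{-2}+o(1)$, with $C$ independent of $L$.
\end{lemma}

\begin{lemma}[The limit law]\label{lem:ZD}
Put $h_L(\mu)=\mu/(\mu^2+L^2)$. The limit \eqref{kinf} exists in probability, and
\[
\kappa_i^\infty=-\frac1\pi\lim_{L\to\infty}\sum_{j\ne i}|V_{ij}|^2\Big[\frac1{\omega^\infty_j-\omega^\infty_i}-h_L(\omega^\infty_j)\Big].
\]
Under the Palm measure, the mark $\kappa^\infty$ of the point at the origin has density $2\pi^{-1}(1+\kappa^2)^{-2}$.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{thm:GUE}]
Fix $L_0$ and cut $[-L_0,L_0]$ into intervals $I_\alpha$ of small length $b$. Let $I_\alpha'$ be the concentric subinterval of length $b(1-b)$. Let $\Omega$ be the event that each $I_\alpha$ contains at most one $\mu_i$, and that these $\mu_i$ lie in $\bigcup I'_\alpha$. By Theorem \ref{thm:input}(e), $\limsup\mathbb P(\Omega^c)\le CL_0b$.

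Choose smooth $f_\alpha$ supported in the interior of $I_\alpha$ and equal to 1 on $I'_\alpha$. On $\Omega$, the traces $\tr f_\alpha(\wh H)$ and $\tr\wh Hf_\alpha(\wh H)$ record which intervals are occupied, and where. The traces $\tr\prod_k(f_{\alpha_k}(\wh H)A)$ are the cyclic products $A_{i_1i_2}\cdots A_{i_si_1}$ among these levels. Their real and imaginary parts are traces of local words.

Finitely many cyclic products determine a Hermitian matrix of fixed size up to conjugation by diagonal phases. Thus a continuous compactly supported test function, once averaged over the phases, is a continuous function of these traces. Theorem \ref{thm:rep} allows us to replace $\wh J$ by $V$. Given $H$, the matrix $V$ is GUE in the eigenbasis. We conclude by Theorem \ref{thm:input}(e), letting $b\to0$ and then $L_0\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Perturbation theory and \eqref{drude} give $v_i=\wh J_{ii}$ and
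\[
-\rho\kappa_i=\frac{Q_{ii}}{2\sigma^2}+\sum_{j\ne i}\frac{|\wh J_{ij}|^2}{\mu_j-\mu_i}
=(\re\Sigma_K)_{ii}-\wh J_{ii}^2h_K(\mu_i)+\sum_{j\neq i}|\wh J_{ij}|^2\Big[\frac1{\mu_j-\mu_i}-h_K(\mu_j)\Big].
\]
Take $K=N^\e$, with $\e$ so small that Lemma \ref{lem:iso} applies and Theorem \ref{thm:rep} applies to words of length at most 2 with $r=2K^3$. Consider levels with $|\mu_i|\le L_0$. The first term tends to zero in probability by Lemma \ref{lem:iso}, and the second is $O_\prec(K^{-2})$. For $|\mu_j|\ge K^3$ the bracket is $O(K^2/\mu_j^2)$, so by \eqref{mic1} these $j$ contribute $O_\prec(K^{-1})$. Hence $\kappa_i-\kappa_i(\wh J)\to0$ in probability, where
\[
\kappa_i(A)=-\frac1\rho\sum_{j\ne i}|A_{ij}|^2\theta(\mu_j/K^3)\Big[\frac1{\mu_j-\mu_i}-h_K(\mu_j)\Big].
\]

Use the notation of the previous proof. Let $\tilde f_\alpha$ be smooth, supported in $I_\alpha$, and equal to 1 near the support of $f_\alpha$. On $\Omega$, for $\mu_i\in I_\alpha$, we have $-\rho\kappa_i(A)=\sum_{k,j}F(\mu_k,\mu_j)|A_{kj}|^2$ with
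\[
F(\mu,\mu')=f_\alpha(\mu)(1-\tilde f_\alpha(\mu'))\theta(\mu'/K^3)\Big[\frac1{\mu'-\mu}-h_K(\mu')\Big].
\]
This is the trace of a $2K^3$-local word. By Theorem \ref{thm:rep}, it therefore suffices to find the limit of $\{(\omega_i,V_{ii},\kappa_i(V))\}$.

We may remove $\theta$ from $\kappa_i(V)$ by the same tail bound. Write the bracket as
\[
\Big[\frac1{\mu_j-\mu_i}-h_L(\mu_j)\Big]+(h_L-h_K)(\mu_j),\qquad L\ge L_0 \text{ fixed}.
\]
Given $H$, the sum $\sum_j|V_{ij}|^2(h_L-h_K)(\mu_j)$ has mean $\re\tr(\wh G_L-\wh G_K)$ and variance at most $2L^{-1}\im\tr\wh G_L$. By Lemma \ref{lem:micro} and Theorem \ref{thm:input}(a), it tends to zero in probability as $N\to\infty$ and then $L\to\infty$. So does its term $j=i$.

In the sum coming from the first bracket, the terms with $|\mu_j|>L'\ge2L$ have total expected size $O_L(\E\im\tr\wh G_{L'}/L')$. By Lemma \ref{lem:micro}, this vanishes as $N\to\infty$ and then $L'\to\infty$. The remaining terms converge jointly in law by Theorem \ref{thm:input}(e). Lemma \ref{lem:ZD} now gives the convergence of the marked process.

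The number of points in a bounded interval is bounded in $L^2$ by Theorem \ref{thm:input}(e). Also, $V_{ii}$ is independent of $\kappa_i^\infty$. So \eqref{intensity} follows from Lemma \ref{lem:ZD}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:sample}]
Let $\psi$ be a smooth compactly supported function minus its mean under the limit law. Let $\tilde\kappa_i$ be the numbers in the corollary. Averaging over windows of $L$ spacings gives
\[
\frac1N\E\Big|\sum_{\lambda_i\in I}\psi(\tilde\kappa_i)\Big|\le\int_I\E\Big|\frac1L\sum_{|\omega_i|\le L/2}\psi(\kappa_i)\Big|\frac{\dd E}{N\Delta(E)}+o(1),
\]
where $\omega_i$ and $\kappa_i$ are defined at the energy $E$. The integrand is uniformly bounded by Lemma \ref{lem:micro}. For each $E$, the expectation converges by Theorem \ref{thm:main} to the corresponding one for the limiting process. That process is stationary and ergodic, because the sine process is mixing and the $V_{ij}$ are independent. Hence the limit tends to zero as $L\to\infty$. Since $I$ contains order $N$ eigenvalues, the claim follows.
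\end{proof}

\section{Eigenvector rotation estimates}\label{sec:rot}

\subsection{The rotation identity}
Let $1\le r\le K$ and $R_0:=2K^3\le K_*$. Call an index $i$ \emph{near} if $|\mu_i|\le R_0$, and put
\[
\chi=\theta(\wh H/K^3)\im\wh G_K .
\]
We write $\partial_M$ for the derivative with respect to $\wh H$ in the direction $M$, extended complex linearly. Let $O=O(H)$ be $\wh J$, or the real or imaginary part of some $\Sigma_{K'}-\ii\rho$ with $K'\ge R_0$. In each case, \eqref{mic1} and \eqref{mic2} give
\begin{equation}\label{condO}
\|\Pi_rO\Pi_r\|\prec r,\qquad\sum_jw_j|O_{pj}|^2\prec R_0\ \ (p\text{ near}),\qquad\|\Pi_{R_0}(\partial_MO)\Pi_{R_0}\|\prec\varpi\|M\| .
\end{equation}
Here $\varpi=N^{-1/2}$ for $\wh J$, and $\varpi=N^{-1/2}+1/K'$ otherwise. For the last bound, note that $\|\partial_M\wh J\|\lesssim N^{-1/2}\|M\|$, that $\|\partial_MQ\|\lesssim N^{-1}\|M\|$, and that $\partial_M\wh G_{K'}=-\wh G_{K'}M\wh G_{K'}$.

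\begin{lemma}\label{lem:rot}
Let $Y=Y(\wh H,O)$ be a finite sum of terms $\E_V[\Psi(\ft)\mathcal W]$. Here $\mathcal W$ is an $r$-local word, $\ft$ is a vector of real traces of $r$-local words, and all letters have the form $\alpha O+\beta V$ with real $|\alpha|,|\beta|\le1$. Assume that $\Psi$ and $\nabla\Psi$ are bounded. Then
\begin{equation}\label{rot}
\E\Big[\tr\chi\,\tr OY-\tr\chi O\,\tr Y-\sum_{i,j,p}(O\chi O)_{pj}\frac{\partial Y_{ji}}{\partial O_{pi}}\Big]\prec\frac{r^C}K+K^C\big(g_0^{-1/6}+\varpi\big),
\end{equation}
where $C$ depends only on the lengths of the words.
\end{lemma}

\begin{proof}
Let $Z=\chi OY$ and $\mathcal X=[\wh H,Z]$. Since $\tr H\mathcal X=0$, Gaussian integration by parts gives
\begin{equation}\label{ibp}
0=\E\sum_{x,y}Ns_{xy}\big(\partial_{e_ye_x^*}\mathcal X\big)_{yx}.
\end{equation}
We split the derivative into the part through $O$ and the part with $O$ held fixed. In the latter we write $Ns_{xy}=1+(Ns_{xy}-1)$. This produces three terms.

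\emph{The derivative through $O$.} This term equals
\[
\sum_{k,l,p,q\text{ near}}\frac{\partial\mathcal X_{kl}}{\partial O_{pq}}\,(\partial_{M^{kl}}O)_{pq},\qquad M^{kl}_{yx}=Ns_{xy}u_k(y)\bar u_l(x).
\]
We have $\|M^{kl}\|\le N\|u_k\|_\infty\|u_l\|_\infty\prec1$. So the term is $O_\prec(K^C\varpi)$ by \eqref{condO}.

\emph{The term with $Ns_{xy}-1$.} In the eigenbasis it equals
\[
\sum_{i,j,k,l}\Av_a\big[\mathring\xi^{ik}(a)\,(S\mathring\xi^{lj})(a)\big]\big(\partial_{u_iu_j^*}\mathcal X\big)_{kl}.
\]
Differentiating a word in the direction $u_iu_j^*$ replaces one of its spectral projections by $u_iu_j^*$. It also replaces the kernel by its divided difference at $(\mu_i,\mu_j)$ in the corresponding variable. This divided difference is $O(K^Cw_iw_j)$, and it vanishes unless $i$ or $j$ is near. All other indices of the word stay near.

Suppose that $j$ is near; the other case is symmetric. Then $l$ is near as well, so $\mathring\xi^{lj}$ has norm at most $\zeta$ in $L^2(\Av_a)$. If $i$ is near, so is $k$, and $\mathring\xi^{ik}\prec1$. If $i$ is not near, there are two possibilities. Either $k=i$, or $k$ is near and the word contains an entry $A_{pi}$ of a letter with $p$ near. This includes the case where the derivative falls on a trace. Uniformly in $a$, the sum over such $i$ is then bounded by $O_\prec(K^C)$ times
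\[
\sum_iw_i(\xi^{ii}+1)\qquad\text{or}\qquad(\xi^{kk})^{1/2}\Big(\sum_iw_i|A_{pi}|^2\Big)^{1/2}\Big(\sum_iw_i\xi^{ii}\Big)^{1/2}.
\]
Both are $O_\prec(K^C)$ by \eqref{mic1} and \eqref{condO}; the first two bounds in \eqref{condO} also hold for $V$. Thus the whole term is at most $\zeta\cdot O_\prec(K^C)$. Its expectation is $O_\prec(K^Cg_0^{-1/6})$ by \eqref{que}.

\emph{The mean-field term.} This term does not depend on the basis. Put $U^{li}=u_lu_i^*$. Since $\sum_{l,i}[Z,U^{li}]_{li}=0$, the term equals
\[
\sum_{l,i}(\mu_l-\mu_i)(\partial_{U^{li}}Z)_{li}=\sum_{l,i}\big(\partial_{[\wh H,U^{li}]}Z\big)_{li}.
\]
After the average over $V$, the function $Z(\wh H,O)$ commutes with unitary conjugation. Hence $\partial_{[\wh H,U]}Z+\partial^O_{[O,U]}Z=[Z,U]$, where $\partial^O$ is the derivative in $O$. So the term equals $-\sum_{l,i}(\partial^O_{[O,U^{li}]}Z)_{li}$. Inserting $[O,U^{li}]_{pq}=O_{pl}\delta_{iq}-\delta_{pl}O_{iq}$, we obtain the bracket in \eqref{rot} plus
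\[
\sum_{i,j,l,q}\chi_{ll}O_{lj}O_{iq}\frac{\partial Y_{ji}}{\partial O_{lq}} .
\]
All four indices here lie in the range of $\Pi_r$, and $\chi\le1/K$. So this sum is $O_\prec(r^C/K)$, and \eqref{rot} follows from \eqref{ibp}.
\end{proof}

We apply the lemma with $K$ a small power of $N$. By Theorem \ref{thm:input}(a) and \eqref{mic1}, we then have $\tr\chi=\rho+O_\prec(K^{-1})$.

\subsection{Proof of Lemma \ref{lem:iso}}
Rename the parameter of the lemma $K'$, and take $K=(K')^{c_1}$ for a small constant $c_1>0$. Let $O$ be the real or imaginary part of $\Sigma_{K'}-\ii\rho$. With $m=m(E+\ii0)$, the estimates \eqref{GQ} and \eqref{kubo} give
\[
\tr\big(\im\wh G_K(\Sigma_{K'}-\ii\rho)\big)=-\tfrac12\im m^2+\rho m-\ii\rho^2+O_\prec(K^{-1})=O_\prec(K^{-1}).
\]
By \eqref{mic2}, the cutoff in $\chi$ changes this trace by $O_\prec(K^{-2}+K/K')$. Hence $\tr\chi O\prec K^{-1}$.

Take $Y=f^2Of^2$ with $f=\theta(\wh H/r)$. Then $\tr OY=\|fOf\|_\HS^2$. The last sum in \eqref{rot} equals $\tr f^2\,\tr(f^2O\chi O)$, which is $O_\prec(r^2/K)$ by \eqref{mic2}. Therefore
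\[
\E\|fOf\|_\HS^2\prec r^C/K+K^C/K' ,
\]
where we used $K'\le g_0^{1/6}$. Choosing $c_1$ and then $c$ small proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:rep}}
For $u\ge0$, put
\[
\Phi_u(\wh H,O)=\E_V\Psi\big(\ft(e^{-u}O+\sqrt{1-e^{-2u}}\,V)\big),\qquad (Y_u)_{ji}=\frac{\partial\Phi_u}{\partial O_{ij}}.
\]
The function $\Phi_u$ solves the Ornstein--Uhlenbeck equation in $O$. Hence
\begin{equation}\label{OU}
\E\Psi(\ft(\wh J))-\E\Psi(\ft(V))=\int_0^\infty\E\Big[\tr OY_u-\sum_{i,j}\frac{\partial(Y_u)_{ji}}{\partial O_{ji}}\Big]_{O=\wh J}\dd u .
\end{equation}
The gradient of the trace of a local word is a sum of local words. So Lemma \ref{lem:rot} applies to $e^uY_u$, uniformly in $u$.

Choose $K=N^{\e_1}$ with $\e_1$ so small that $K^{C+1}\le N^{\delta/6}$. By \eqref{kubo} and \eqref{mic1},
\[
\tr\chi\wh J\prec K^{-1/2},\qquad\|\Pi_r(\wh J\chi\wh J-\im\Sigma_K)\Pi_r\|\prec K^{-2}.
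\]
By Lemma \ref{lem:iso}, we may then replace $(O\chi O)_{pj}$ in \eqref{rot} by $\rho\delta_{pj}$, at a cost $O_\prec(r^CK^{-c/2})$. We may assume $c\le1$. Thus the integrand in \eqref{OU} is $O_\prec(e^{-u}r^CK^{-c/2})$. The integral tends to zero if $r\le N^\e$ with $\e$ small. \qed

\section{Analysis of the loop hierarchy}\label{sec:hier}

We prove Theorem \ref{thm:kubo}. Fix $0<\e\le\delta/3$ and a much smaller $\tau>0$. Put
\[
\Lambda=N^\tau,\qquad\eta_0=\Lambda/n^2,\qquad t_0=1-\eta_0 .
\]
In this section, the exponent $C$ in $\Lambda^C$ is an absolute constant. Let $\mathsf P(\eta)$ be the statement that $\|\Pi(R)J\Pi(R)\|\prec\Lambda\sqrt R$ uniformly in $R\ge\eta$. Step 1 proves $\mathsf P(\eta_0)$, and Steps 2--4 pass from $\mathsf P(\Lambda\eta)$ to $\mathsf P(\eta)$.

\subsection{Step 1: Above the Thouless energy}
Let $z$ be in the bulk, with $c\eta_0\le\eta:=\im z\le1$. Let $z'\in\{z,\bar z\}$, and write $G'=G(z')$, $m'=m(z')$. We claim that
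\begin{equation}\label{init}
\|GJG'\|\prec\eta^{-3/2},\qquad\av{GJG'}_a\prec\eta^{-1/2}B,\qquad N^{-1}\tr GJG'J=\sigma^2mm'+O_\prec(B).
\end{equation}

Let $\mathsf x$ equal $(b-a)_1\in(-n/2,n/2]$ on block $b$. Then $J=\ii[H,\mathsf x]$ away from the blocks opposite to $a$, and $P_a\mathsf x=0$. Since $\ell=\ell(\eta)\lesssim n\Lambda^{-1/2}$, Theorem \ref{thm:input}(d) gives
\begin{equation}\label{comm}
P_aGJG'=\ii P_a\big((z-z')G\mathsf xG'-G\mathsf x\big)+O_\prec(N^{-D}).
\end{equation}

Take $z'=z$. The blocks of $GJG$ are then $-\ii(b-a)_1P_aGP_b$, up to negligible errors. Cut the torus into boxes of side $N^{\tau'}\ell$, with $\tau'$ arbitrarily small. Only adjacent boxes interact. On a pair of them, $GJG$ is the commutator of $G$ with a function of size $O(N^{\tau'}\ell)$. Hence $\|GJG^*\|=\|GJG\|\prec\ell/\eta$. This proves the first bound. It also proves $\mathsf P(\eta_0)$, because $\|\Pi(\eta)J\Pi(\eta)\|\le2\eta^2\|GJG\|$.

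Next, \eqref{comm} gives $\av{GJG'}_a=\ii(z-z')\nu\sum_b(b-a)_1\tr(GE_bG'E_a)$ up to negligible errors. We apply Theorem \ref{thm:input}(c) and (d). The contribution of $\Theta$ vanishes by parity, and the error is $O_\prec(\eta\nu\ell^{d+1}B^2)=O_\prec(\ell B)$.

Finally, \eqref{comm} gives $\tr GJGJ=-\tr GQ+O_\prec(N^{-D})$. So the third claim for $z'=z$ is \eqref{GQ}. By Ward's identity and \eqref{comm},
\[
\frac1N\tr(\im G\,J\im G\,J)=\frac{\eta^2}N\|GJG\|_\HS^2=\eta^2\sum_bb_1^2\Theta_{0b}+O_\prec(\nu\eta^2\ell^{d+2}B^2),
\]
with $\Theta=|m|^2(1-|m|^2S)^{-1}$. Up to negligible errors, the sum equals $\sigma^2|m|^4(1-|m|^2)^{-2}$. Since $(1-|m|^2)\im m=\eta|m|^2$, the right side is $\sigma^2(\im m)^2+O_\prec(B)$. The case $z'=\bar z$ now follows from
\[
\tr GJG^*J=2\tr(\im G\,J\im G\,J)+\re\tr GJGJ .
\]

\subsection{Step 2: The loop with one current}
Let $N^{-1+\e}\le\eta_1\le\eta_0$, and assume $\mathsf P(\Lambda\eta_1)$. Put $K=N\eta_1$. Consider $z_j=E\pm\ii\eta_j$, where either $\eta_2=\eta_1$ or $\eta_1\le\eta_2\le N^{-1+\delta/3}$. Run the two flows for $t\in[t_0,1]$, and write
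\[
\rho_j=|\im m(z_j)|,\qquad\eta_{j,t}=\eta_j+(1-t)\rho_j,\qquad\eta_t=\eta_{1,t},\qquad B_t=\Lambda/(N\eta_t).
\]
By Theorem \ref{thm:input}(a), \eqref{block} and Ward's identity,
\begin{equation}\label{ap1}
\gamma_j\prec B_t,\quad\av{|G_j|}_a\prec1,\quad\|P_a|G_j|P_a\|\prec\nu B_t,\quad\av{G_jG_j^*}_a=\frac{\rho_j+O_\prec(B_t)}{\eta_{j,t}}.
\end{equation}
By monotonicity, $\|\Pi(R)J\Pi(R)\|\prec\Lambda^2\sqrt R$ for all $R\ge\eta_1$. Between dyadic shells of radii $R\le R'$, the matrix $J$ thus has norm $O_\prec(\Lambda^2\sqrt{R'})$ and rank $O_\prec(NR)$. Summing over the shells gives, for $i,j\in\{1,2\}$,
\begin{equation}\label{ap2}
\big\||G_i|^{1/2}J|G_j|^{1/2}\big\|\prec\Lambda^2\eta_t^{-1/2},\qquad\big\||G_i|^{1/2}J|G_j|^{1/2}\big\|_\HS\prec\Lambda^2N^{1/2}.
\end{equation}
By a net argument in $t$, \eqref{ap1} and \eqref{ap2} hold simultaneously for all $t\in[t_0,1]$. We claim that
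\begin{equation}\label{one}
\|\mathsf j_t\|_\infty\prec\Lambda^C\eta_t^{-1/2}K^{-1}.
\end{equation}

Taking block averages in \eqref{dX} gives
\[
\dd\mathsf j=(\mathcal LS\mathsf j+\mathcal R)\dd t+\dd\mathcal M,\qquad\mathcal L_{ab}=\nu^{-1}\tr P_aG_1P_bG_2 .
\]
Here $\mathcal M$ is a martingale with $\mathcal M_{t_0}=0$, and $\mathcal R$ collects the terms containing $\gamma_1$ or $\gamma_2$. By \eqref{ap1} and \eqref{ap2},
\[
\|P_aG_j\|_\HS^2\prec\nu/\eta_t,\qquad\|XP_a\|_\HS+\|P_aX\|_\HS\prec\Lambda^2\nu^{1/2}/\eta_t,\qquad\|P_bXP_a\|\prec\Lambda^2\nu B_t\eta_t^{-1/2}.
\]
The first two bounds give $\mathcal R\prec\Lambda^2B_t\eta_t^{-3/2}$. The martingale consists of $\nu^{-1}\tr(XP_aG_1\dd H)$, $\nu^{-1}\tr(G_2P_aX\dd H)$ and $\nu^{-1}\tr(G_2P_aG_1\dd J)$, up to signs. By \eqref{QV}, its quadratic variation has rate $O_\prec(\Lambda^4B_t^2\eta_t^{-2})$. The Burkholder--Davis--Gundy inequality gives $\mathcal M_t\prec\Lambda^2B_t\eta_t^{-1/2}$.

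By Cauchy--Schwarz and \eqref{ap1},
\[
\|\mathcal L\|_{\infty\to\infty}\le\tfrac12(1+O_\prec(B_t))\big(\rho_1/\eta_{1,t}+\rho_2/\eta_{2,t}\big).
\]
So the linear equation amplifies its input at time $s$ by at most $C\eta_s/\eta_t$ at time $t$.

At time $t_0$, the two spectral parameters agree up to conjugation and an error $O(\eta_2-\eta_1)$. Thus \eqref{init}, \eqref{ap2} and the resolvent identity give
\[
\mathsf j_{t_0}\prec\Lambda^C\eta_0^{-3/2}(N^{-1}+\eta_2-\eta_1).
\]
Applying Gr\"onwall's inequality to $\mathsf j-\mathcal M$ yields
\[
\mathsf j_t\prec\Lambda^C\eta_t^{-1/2}\Big(\frac1{N\eta_t}+\frac{\eta_2-\eta_1}{\sqrt{\eta_0\eta_t}}\Big).
\]
If $\eta_2\ne\eta_1$, then $K\le N\eta_2\le g_0^{1/3}$, so the last fraction is at most $1/K$. This proves \eqref{one}.

\subsection{Step 3: The loop with two currents}
Let $\mathcal C_t=N^{-1}\tr G_1JG_2J=N^{-1}\tr XJ$. We claim that for $t\in[t_0,1]$,
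\begin{equation}\label{two}
\mathcal C_t=\sigma^2m(z_1)m(z_2)+O_\prec\big(\Lambda^C(K^{-1}+n^{-1})\big).
\end{equation}
At $t_0$ this follows from \eqref{init}, since matching the two spectral parameters costs $O_\prec(\Lambda^C(\eta_2-\eta_1)/\eta_0)$. We now bound the terms of $\dd\mathcal C$ obtained from \eqref{dX}.
\begin{itemize}
\item By \eqref{ap2}, the trace norms of $G_1JG_2JG_1$ and $G_2JG_1JG_2$ are $O_\prec(\Lambda^4N/\eta_t)$. So the terms with $S\gamma_j$ are $O_\prec(\Lambda^4B_t/\eta_t)$.
\item The remaining drift in \eqref{dX} gives $\Av_a[(S\mathsf j+S'(\gamma_2-\gamma_1))_a\av{G_2JG_1}_a]$. By \eqref{one}, \eqref{ap1} and \eqref{ap2}, this is $O_\prec(\Lambda^C/(K\eta_t))$.
\item The covariation $N^{-1}\tr(\dd X\,\dd J)$ has rate $O_\prec(1+\|\mathsf j\|_\infty)$. Its integral is $O_\prec(\Lambda^C\sqrt{\eta_0})=O_\prec(\Lambda^C/n)$.
\item For $A=|G_i|^{1/2}A'|G_j|^{1/2}$, the rate \eqref{QV} is $O_\prec(B_t\|A'\|_\HS^2/\eta_t)$. In every martingale term of $N\dd\mathcal C$, we have $\|A'\|_\HS^2\prec\Lambda^CN/\eta_t$. So the martingale part of $\mathcal C$ is $O_\prec(\Lambda^C/K)$.
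\end{itemize}
Integrating in $t$ proves \eqref{two}.

\subsection{Step 4: The operator norm}
Take $z_1=E+\ii\eta_1$ and $z_2=\bar z_1$. Then $X=GJG^*$ is Hermitian. Put $T_q=\tr|X|^q$. Ward's identity and \eqref{two}, used with all signs, give
\[
T_2=\eta_t^{-2}\tr(\im G\,J\im G\,J)\prec N\eta_t^{-2}.
\]
Similarly, \eqref{one} shows that with high probability
\begin{equation}\label{small}
|\av X_a|\le\eta_t^{-1/2},\qquad|\av{XG}_a|\le\eta_t^{-3/2},\qquad|\av{G^*XG}_a|\le\eta_t^{-5/2}.
\end{equation}
Moreover, $\|GP_a\|^2\prec\nu B_t/\eta_t$ by \eqref{ap1}. Hence, for $k\ge1$,
\begin{equation}\label{beta}
\av{G^*|X|^kG}_a\prec\frac{B_t}{\eta_t}T_k,\qquad\nu\sum_a|\av{X^kG}_a|^2\prec\frac{B_t}{\eta_t}T_k^2 .
\end{equation}
The second bound follows from the first by Cauchy--Schwarz.

Fix an integer $p\ge2$ and apply It\^o's formula to $T_{2p}$. The drift in \eqref{dX} contributes at most $O_\prec(B_t/\eta_t)T_{2p}+C_p\eta_t^{-5/2}T_{2p-1}$. The second-order term is $\mathcal H(\dd X)$, where
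\[
\mathcal H(Y)=p\sum_{k+k'=2p-2}\tr X^kYX^{k'}Y .
\]
This quadratic form satisfies $0\le\mathcal H(Y)\le p(2p-1)\tr X^{2p-2}Y^2$ for Hermitian $Y$. Thus we may separate the noise $G\,\dd J\,G^*$ from the rest, at the cost of a factor $1+(10p)^{-1}$ on the rest. The separated part contributes $O(\eta_t^{-3}T_{2p-2})$. The rest is $\mathcal H(G\,\dd H\,X+X\,\dd H\,G^*)$, whose rate is
\[
2p\,\nu\sum_{k+k'=2p-2}\sum_{a,b}S_{ab}\Big(\av{G^*X^kG}_a\av{X^{k'+2}}_b+\re\av{X^{k+1}G}_a\av{X^{k'+1}G}_b\Big).
\]
We bound its terms as follows.
\begin{itemize}
\item The first product with $k=0$ gives $2p(\rho_1+o(1))T_{2p}/\eta_t$.
\item The first product with $k=1$, and the second with $k=0$ or $k'=0$, give $O(\eta_t^{-5/2}T_{2p-1})$ by \eqref{small}.
\item By \eqref{beta}, every other term is $O_\prec(B_t/\eta_t)T_qT_{2p-q}$ with $2\le q\le2p-2$. By log-convexity, $T_qT_{2p-q}\le T_2T_{2p-2}$. So these terms are $O_\prec(\Lambda\eta_t^{-4})T_{2p-2}$.
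\end{itemize}
Using $T_{2p-1}^2\le T_{2p}T_{2p-2}$ and Young's inequality, we obtain for large $N$
\[
\frac{\dd}{\dd t}\E T_{2p}\le\Big(2p+\frac12\Big)\frac{\rho_1}{\eta_t}\E T_{2p}+\Lambda^2\eta_t^{-4}\E T_{2p-2}+N^{-D}.
\]
At $t_0$ we have $T_{2p}\le\|X\|^{2p-2}T_2\prec N\eta_0^{1-3p}$ by \eqref{init}. Since $2p+\frac12<3p-1$, induction on $p$ gives
\[
\E T_{2p}\le C_p\Lambda^{2p}N\eta_t^{1-3p}.
\]
As $p$ is arbitrary, $\|GJG^*\|\prec\Lambda\eta_1^{-3/2}$ at $t=1$. Hence $\|\Pi(\eta_1)J\Pi(\eta_1)\|\prec\Lambda\sqrt{\eta_1}$. The same argument applies at every scale between $\eta_1$ and $\min(\Lambda\eta_1,\eta_0)$, which proves $\mathsf P(\eta_1)$.

\begin{proof}[\bf Proof of Theorem \ref{thm:kubo}]
After $O(1/\tau)$ iterations we reach $\mathsf P(N^{-1+\e})$. Since $\tau$ and $\e$ are arbitrary, \eqref{opJ} follows by monotonicity. The first claim in \eqref{kubo} is \eqref{two} at $t=1$, because $K_1\le n$. The second follows from \eqref{one} and the identity $|\tr(J\im G(z_1))|=N\eta_1|\Av_a\av{G(z_1)JG(z_1)^*}_a|$.
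\end{proof}

\appendix
\section{Proof of Lemmas \ref{lem:micro} and \ref{lem:ZD}}\label{app}

\subsection{Proof of Lemma \ref{lem:micro}}
Let $z=E+\ii L/N$, $m_N=\tr\wh G_L$ and $\beta_i=(\mu_i-\ii L)^{-1}=O(w_i)$. Put
\[
\mathcal P=1+zm_N+m_N^2,\qquad \mathring G_a=\av{G(z)}_a-m_N=\sum_i\beta_i\mathring\xi^{ii}(a).
\]
Since $1+zm_N=N^{-1}\tr HG$, Gaussian integration by parts gives
\begin{equation}\label{loop}
\E|\mathcal P|^2=-\E\big[\bar{\mathcal P}\Av_a\mathring G_a(S\mathring G)_a\big]-\E\Big[(\bar z+2\bar m_N)\sum_{i,j}\beta_i\bar\beta_j^2\big(\delta_{ij}+\Av_a\mathring\xi^{ji}S\mathring\xi^{ij}\big)\Big].
\end{equation}
Note that $m_N\prec1$. We show that the terms containing $\mathring G$ or $\mathring\xi$ are $o(1)$.

Let $K=K_*^{1/2}$, and write $\beta_i=(\mu_i-\ii K)^{-1}+\beta_i'$. The first part contributes $O_\prec(K^{-1})$ to $\mathring G$ by Theorem \ref{thm:input}(a). For $|\mu_i|>K_*$ we have $\beta'_i=O(Kw_i^2)$, so these indices contribute $O_\prec(K/K_*)$. The remaining indices contribute $\zeta\cdot O_\prec(1)$ in $L^2(\Av_a)$.

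Next consider $\sum_{i,j}w_iw_j^2\Av_a|\mathring\xi^{ij}|^2$. Pairs with $|\mu_i|,|\mu_j|\le K_*$ give at most $\zeta^2$. Pairs with $|\mu_j|>K_*$ give $O_\prec(K_*^{-1})$, by $|\xi^{ij}|^2\le\xi^{ii}\xi^{jj}$ and \eqref{mic1}. For pairs with $|\mu_i|>K_*\ge|\mu_j|$, we use \eqref{block} in the form
\[
\sum_{|\mu_i|\le R}|\xi^{ij}(a)|^2\le\xi^{jj}(a)\,\frac N\nu\|P_a\Pi_R\|^2\prec R\,(R^{-1}+g_0^{-1}).
\]
Summing over dyadic $R\ge K_*$, these pairs also give $O_\prec(K_*^{-1})$.

By \eqref{que}, only the term with $\delta_{ij}$ remains in \eqref{loop}. We have $|\sum_i\beta_i\bar\beta_i^2|\le\im m_N/L^2$ and $|m_N|^2\lesssim1+|\mathcal P|$. Hence $\E|\mathcal P|^2\le CL^{-2}(1+\E|\mathcal P|)+o(1)$, and so $\E|\mathcal P|^2\le C'L^{-2}+o(1)$. Finally, $\mathcal P=(m_N-m(z))(m_N-1/m(z))$, and the second factor has imaginary part at least $\im m(z)$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:ZD}}
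Under the Palm measure, the other points of the sine process form a determinantal process with a Hermitian kernel. This process has intensity at most 1 and is symmetric under reflection. Let $\epsilon_j$ be independent standard exponential variables, which is the law of the $|V_{ij}|^2$ for $j\neq i$. For odd $f\in L^1\cap L^2$, the sum below is centered, and
\begin{equation}\label{var}
\E\Big|\sum_j\epsilon_jf(\omega_j^\infty)\Big|^2\le2\int f^2 .
\end{equation}
This proves the existence of \eqref{kinf}. It also shows that the sharp cutoff may be replaced by subtracting $h_L(\omega^\infty_j-\omega^\infty_i)$. Replacing this by $h_L(\omega_j^\infty)$ costs $O(1/L)$ in probability.

To identify the law, we use Hua's consistency theorem \cite[Section 3]{BO}. It implies that if a Hermitian $M\times M$ matrix $A$ has density proportional to $\det(1+A^2)^{-M-1}$, then $A_{11}$ has density $2\pi^{-1}(1+\kappa^2)^{-2}$.

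Under the substitution $\alpha_j=\cot(\vartheta_j/2)$, the eigenvalue density of $A$ becomes proportional to
\[
\prod_{j<k}|e^{\ii\vartheta_j}-e^{\ii\vartheta_k}|^2\prod_j|1-e^{\ii\vartheta_j}|^2 .
\]
This is the Palm measure of the circular unitary ensemble of size $M+1$. By unitary invariance, $A_{11}$ has the law of $\sum_j\epsilon_j\cot(\vartheta_j/2)/\sum_j\epsilon_j$.

Put $\vartheta_j=2\pi\omega_j/(M+1)\in(-\pi,\pi)$. As $M\to\infty$, the points $\omega_j$ converge to the Palm sine process, and $M^{-1}\cot(\vartheta_j/2)-1/(\pi\omega_j)\to0$ locally. The bound \eqref{var} also holds for these points, and it controls the tails uniformly in $M$. Hence $A_{11}$ converges in law to $-\kappa^\infty$. Since the law of $A_{11}$ is symmetric and does not depend on $M$, the lemma follows. \qed

\end{document}
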